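\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cI}{\mathcal I}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}

\title{A Zero-Set Criterion for Fourier Frames\\ on Integer-Base Self-Similar Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

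\begin{document}
\maketitle

\begin{abstract}
We characterize the self-similar measures
\[
\mu_{b,D}=\ast_{j=1}^{\infty}\frac1{|D|}\sum_{d\in D}\delta_{db^{-j}}
\]
that admit a Fourier frame, for every integer base $b\ge2$ and every finite digit set $D\subset\Z$. No separation is assumed. A frame exists if and only if the $b$-adic rational zeros of the mask satisfy a Poincar\'e inequality, and this can be decided by a finite algorithm. For prime-power bases, the existence of a frame is equivalent to spectrality. For other bases it need not be: the Cantor measure with base $30$ and digits $\{0,1,7,13,19,20\}$ has a Fourier frame, but no orthonormal basis or tight frame of exponentials. Under strong separation, the characterization extends to all contraction ratios $b^{-1/m}$.
\end{abstract}

\section{Introduction}

A Fourier frame gives stable expansions in exponentials where an orthogonal basis may be unavailable. Jorgensen and Pedersen~\cite{JP} showed that the middle-third Cantor measure has no orthonormal basis of exponentials, and Strichartz~\cite{Str} asked whether it has a Fourier frame. De Dios Pont, Liehr and Taylor~\cite{PLT} and Fu, Song and Wang~\cite{FSW} recently proved that it does not. That measure was the test case for a general question, which Dutkay, Haussermann and Lai~\cite[Section~10]{DHL} list as a major open problem: which non-spectral self-similar measures have Fourier frames?

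We answer this question on the line for all integer bases and integer digit sets. Let $D\subset\Z$ have $N\ge2$ elements, and let $\omega_1,\omega_2,\dots$ be independent and uniform on $D$. For $\beta>1$, let $\mu_{\beta,D}$ be the law of $\sum_{j\ge1}\omega_j\beta^{-j}$. Affine maps do not affect the existence of frames, so we assume throughout that
\[
\min D=0,\qquad \gcd D=1.
\]
Write $e(t)=e^{2\pi it}$ and $\T=\R/\Z$. For an integer base $b\ge2$, the mask and its finite set of $b$-adic zeros are
\[
M(\theta)=\frac1N\sum_{d\in D}e(-d\theta),\qquad
\cZ=\{\zeta\in\T: M(\zeta)=0,\ b^j\zeta=0\text{ for some }j\ge1\}.
\]
For a function $f$ of $\omega_1,\dots,\omega_k$, put
\[
x_k=\sum_{j=1}^k\omega_jb^{k-j},\qquad
P_kf(\theta)=\E\bigl[f\,e(-\theta x_k)\bigr],\qquad
\Var f=\E|f-\E f|^2 .
\]
Frame measures, which include weighted Fourier frames, are defined in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:main}
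Let $b\ge2$ be an integer. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\mu_{b,D}$ admits a Fourier frame.
\item $\mu_{b,D}$ admits a frame measure.
\item There is $C>0$ such that, for all $k\ge1$ and all $f:D^k\to\mathbb C$,
\begin{equation}\label{eq:P}
\Var f\le C\sum_{i=0}^{k-1}\Bigl(\frac Nb\Bigr)^{i}
\sum_{\theta\in\T:\ b^i\theta\in\cZ}|P_kf(\theta)|^2 .
\end{equation}
\end{enumerate}
Moreover, there is an algorithm that decides from $(b,D)$ whether these conditions hold.
\end{theorem}

The algorithm tests one explicit finite system of linear matrix inequalities (Proposition~\ref{prop:test}). Often a rank computation is enough. Call $D$ \emph{rigid on} $Z\subset\T$ if every $f:D\to\mathbb C$ with $\sum_df(d)e(-d\zeta)=0$ for all $\zeta\in Z$ is constant.

\begin{corollary}\label{cor:rigid}
If $\mu_{b,D}$ admits a Fourier frame, then $D$ is rigid on $\cZ$. If $D$ is rigid on $\{\zeta\in\cZ:b\zeta=0\}$, then $\mu_{b,D}$ admits a Fourier frame.
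\end{corollary}

For prime-power bases the criterion is purely arithmetic. Let $\Phi_s$ denote the $s$th cyclotomic polynomial.

\begin{corollary}\label{cor:prime}
Let $b=p^a$ with $p$ prime, and let $\cI=\{j\ge1:\Phi_{p^j}(z)\mid\sum_{d\in D}z^d\}$. The following are equivalent: $\mu_{b,D}$ admits a Fourier frame; $\mu_{b,D}$ is spectral; $N=p^{|\cI|}$ and the elements of $\cI$ are distinct modulo $a$. In particular, if $b$ is prime, no singular $\mu_{b,D}$ admits a Fourier frame.
\end{corollary}

In general, frames exist for a strictly larger class than the spectral one.

\begin{corollary}\label{cor:example}
Let $D=\{0,1,7,13,19,20\}$. The Cantor measure $\mu_{30,D}$ admits a Fourier frame. It has no tight frame measure, and hence it is not spectral.
\end{corollary}

The reciprocal-power ratios of \cite{FSW} reduce to the integer case.

\begin{theorem}\label{thm:roots}
Let $\beta>1$ have an integer power, and let $m\ge1$ be least with $b=\beta^m\in\Z$. Let $K$ be the support of $\mu_{\beta,D}$, and suppose that the sets $K+d$, $d\in D$, are disjoint. Then $\mu_{\beta,D}$ admits a Fourier frame if and only if $\mu_{b,D}$ does.
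\end{theorem}

\begin{remark}[Relation to the known obstructions]
Take $D=\{0,\dots,N-1\}$ and $\beta>N$ in Theorem~\ref{thm:roots}. If $N\nmid b$, there is no frame. This was proved in \cite{PLT} for $N=2$ and $m=1$, in \cite{FSW} for $N=2$, and by Fu and Wang~\cite{FW} for all $N$. If $N\mid b$, then $\mu_{b,D}$ is spectral~\cite{LW}, so Theorem~\ref{thm:roots} gives the converse of those results. The case $N=2$, $\beta=\sqrt6$ shows that \cite[Conjecture~5.1]{FSW} does not hold as stated.
\end{remark}

We briefly recall other related work. Dutkay and Lai~\cite{DL} showed that a non-overlapping self-similar measure with a frame has equal weights. Wang~\cite{Wang} and Wang and Tang~\cite{WT} obtained entropy obstructions for overlapping systems, and \cite{WT} settles the case $N=b$. Non-spectral singular measures with frames were constructed by He, Lai and Lau~\cite{HLL}, by convolving with discrete measures, and by Lai and Wang~\cite{LaiWang}, using Moran constructions. The towers of \cite{LaiWang,DHL} multiply finite frame bounds across scales, so they need finite frames that are nearly tight. We add frequency measures across scales instead, and need no tightness.

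The proof runs as follows. Necessity starts from an observation of \cite{FSW,PLT}: for a frame measure $\Gamma$, the measure $|\widehat\mu|^2\Gamma$ is finite, so it collapses to the origin under rescaling. We deduce that rescalings of $\Gamma$ converge to frames carried by the origin and the zeros of the masks. For sufficiency, it is enough to find uniformly bounded frequency measures that almost annihilate functions of the first $n$ digits and satisfy a lower bound up to a compact error. Inequality \eqref{eq:P} supplies them when $n=0$. In general we cut the later digits into long windows. Translates of the zero set detect the functions that are nearly constant along many windows. The remaining functions are detected on a set of frequencies that is rare for functions of the first $n$ digits, by a law of large numbers.

Section~\ref{sec:prelim} collects the background. Section~\ref{sec:glue} proves an abstract gluing principle. Sections~\ref{sec:nec} and~\ref{sec:suff} prove the equivalences in Theorem~\ref{thm:main}. Section~\ref{sec:test} gives the algorithm and the corollaries, Section~\ref{sec:roots} proves Theorem~\ref{thm:roots}, and Section~\ref{sec:scope} discusses what remains.

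\section{Preliminaries}\label{sec:prelim}

Let $\mu$ be a compactly supported probability measure on $\R$, and let $e_\lambda(x)=e(\lambda x)$. A positive Borel measure $\Gamma$ is a \emph{frame measure} for $\mu$ \cite{DHW} if, for some $0<A\le B<\infty$,
\[
A\|f\|^2\le\int|\langle f,e_\lambda\rangle|^2\,d\Gamma(\lambda)\le B\|f\|^2,\qquad f\in L^2(\mu).
\]
It is \emph{tight} if one can take $A=B$. A \emph{Fourier frame} is the case where $\Gamma$ is the counting measure of a set. We write the integral as $\langle S_\Gamma f,f\rangle$. If $\Gamma$ is any finite positive measure, $S_\Gamma$ is a positive compact operator.

\begin{lemma}\label{lem:disc}
If $\mu$ admits a frame measure, then it admits a Fourier frame.
\end{lemma}
\begin{proof}
Freeman and Speegle~\cite{FS} proved that from every norm-bounded continuous frame over a $\sigma$-finite measure one can sample a sequence, possibly with repetitions, that is a frame. Testing on $f=e_\xi$ shows that a frame measure is locally finite, so their theorem applies to $(e_\lambda)$. Since $\|e_\lambda\|=1$, multiplicities in the sequence are at most its upper frame bound. Deleting repetitions therefore leaves a frame.
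\end{proof}

Except in Sections~\ref{sec:glue} and~\ref{sec:roots}, we take $\mu=\mu_{b,D}$. Let $\kappa=\max D$, let $D_k$ be the set of values of $x_k$, and fix $\ell\ge1$ with $b^\ell\zeta=0$ for all $\zeta\in\cZ$. Put $M_k(\theta)=\prod_{i=0}^{k-1}M(b^i\theta)=P_k1(\theta)$, so that $\widehat\mu(b^kt)=M_k(t)\widehat\mu(t)$. There are \emph{no exact overlaps} if $|D_k|=N^k$ for all $k$.

\begin{lemma}\label{lem:overlap}
Each of the conditions \textup{(ii)} and \textup{(iii)} in Theorem~\ref{thm:main} excludes exact overlaps.
\end{lemma}
\begin{proof}
If two words $u\ne v$ give the same value of $x_k$, then $\one_u-\one_v$ violates \eqref{eq:P}. For (ii) we compare translates, as in \cite{DL,WT}. Let $\mu'$ be the law of $\sum_{j>k}\omega_jb^{-j}$. If $y\in D_k$ comes from $r$ words, then $\delta_{yb^{-k}}*\mu'=g_y\mu$ with $0\le g_y\le N^k/r$, so $\|g_y\|^2\le N^k/r$. Also $\|g_0\|^2\ge1/\mu([0,\kappa b^{-k}])\ge cN^k$, with $c>0$ independent of $k$. Since $|\langle g_y,e_\lambda\rangle|=|\langle g_0,e_\lambda\rangle|$, we get $r\le B/(Ac)$. Concatenating an exact overlap with itself would make $r$ unbounded.
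\end{proof}

Suppose there are no exact overlaps. Then $N\le b$, and distinct cylinders of level $k$ differ by translations of size at least $b^{-k}$. By \cite{BG,Schief} the open set condition holds. Hence $\mu$ is the normalized Hausdorff measure of dimension $\log N/\log b$ on its support, and distinct cylinders of one level meet in null sets \cite{Hut}. We then identify $L^2(\mu)$ with $L^2(D^{\mathbb N})$.

Let $V_k$ be the space of functions of the first $k$ digits. For $f\in V_k$,
\begin{equation}\label{eq:factor}
\langle f,e_{b^kt}\rangle=P_kf(t)\,\widehat\mu(t),\qquad
P_{k+j}f(\eta)=P_kf(b^j\eta)\,M_j(\eta).
\end{equation}
Let $E_m$ be the operator that averages out the \emph{first} $m$ digits, with $E_m=I$ for $m\le0$ and $E_\infty f=\E f$. These form a decreasing sequence of orthogonal projections.

\section{An abstract gluing principle}\label{sec:glue}

This section uses no self-similarity. Let $\mathcal C(r)$ be the weak operator closure of the convex set $\{S_\Gamma:\Gamma\text{ finite},\ \|S_\Gamma\|\le r\}$. By convexity it is also the strong closure.

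\begin{theorem}\label{thm:glue}
A compactly supported probability measure $\mu$ admits a frame measure provided there are operators $T_n$ on $L^2(\mu)$ with the following properties.
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item $T_n\in\mathcal C(r)$ for some $r$ independent of $n$.
\item $T_n\to0$ weakly.
\item $T_n+Q_n\ge I$ for some compact self-adjoint $Q_n$.
\end{enumerate}
\end{theorem}
\begin{proof}
Fix finite-rank orthogonal projections $\Pi_n\uparrow I$. We claim that, given $n$ and $\varepsilon>0$, every sufficiently large $p$ has this property: for each $p'>p$ there is $S=S_\Gamma$, with $\Gamma$ finite and $\|S\|\le r$, such that
\begin{equation}\label{eq:block}
\|S^{1/2}\Pi_n\|\le\varepsilon,\qquad
\|(\Pi_{p'}-\Pi_p)f\|\le2\|S^{1/2}f\|+\varepsilon\|f\|\quad\text{for all }f.
\end{equation}
By (A2), some member $T$ of the sequence has $\|T^{1/2}\Pi_n\|<\varepsilon$. By (A3), the spectral projection $F=\one_{[0,1/4)}(T)$ has finite rank. We have $I-F=GT^{1/2}$ with $\|G\|\le2$. Let $p$ satisfy $\|(I-\Pi_p)F\|<\varepsilon/2$, and put $\Pi=\Pi_{p'}-\Pi_p$. Then
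\[
\Pi=\Pi GS^{1/2}+\Pi F+\Pi G(T^{1/2}-S^{1/2}).
\]
Let $S\to T$ strongly, as (A1) allows. Then $S^{1/2}\to T^{1/2}$ strongly. Since $\Pi$ has finite rank, the adjoint of the last term tends to zero in norm. Likewise $S^{1/2}\Pi_n\to T^{1/2}\Pi_n$ in norm. This proves the claim.

Let $\varepsilon_i=2^{-i-1}$, $n_1=1$ and $n_2=2$, and choose $p_1$ for $(n_1,\varepsilon_1)$. At step $i$, first choose $p_{i+1}>p_i$ for $(n_{i+1},\varepsilon_{i+1})$. Next choose $S_i=S_{\Gamma_i}$ satisfying \eqref{eq:block} for $(n_i,\varepsilon_i,p_i,p_{i+1})$. Finally, since $S_i$ is compact, choose $n_{i+2}>n_{i+1}$ with $\|S_i^{1/2}(I-\Pi_{n_{i+2}})\|\le\varepsilon_i$. Then
\[
\|S_i^{1/2}f\|\le\sqrt r\,\|(\Pi_{n_{i+2}}-\Pi_{n_i})f\|+2\varepsilon_i\|f\|.
\]
Let $\Gamma_0$ be Lebesgue measure on $[0,1]$ and let $\Gamma=\sum_{i\ge0}\Gamma_i$. Squaring and summing shows that $S_\Gamma$ is bounded. By \eqref{eq:block} and Minkowski's inequality,
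\begin{equation}\label{eq:esslower}
\|(I-\Pi_{p_1})f\|\le2\|S_\Gamma^{1/2}f\|+\tfrac12\|f\|.
\end{equation}
The operator $S_\Gamma$ is injective, because $\widehat{f\mu}$ is entire and $\Gamma\ge\Gamma_0$. So if $\|f_j\|=1$ and $S_\Gamma^{1/2}f_j\to0$, then $f_j\to0$ weakly. Hence $\Pi_{p_1}f_j\to0$, contradicting \eqref{eq:esslower}. Thus $S_\Gamma$ is bounded below.
\end{proof}

\section{Concentration of frames on the zero set}\label{sec:nec}

A measure $\sigma$ on $\T$ is a \emph{level-$k$ frame} with bounds $A,B$ if
\[
A\,\E|f|^2\le\int|P_kf|^2\,d\sigma\le B\,\E|f|^2,\qquad f:D^k\to\mathbb C.
\]
Testing on the indicator of a word and on $e(\theta x_k)$ shows that $\sigma(\T)\le BN^k$ and that each atom has mass at most $B$. Put $\cZ_k=\{\theta:b^i\theta\in\cZ\text{ for some }0\le i<k\}$.

\begin{proposition}\label{prop:conc}
If $\mu$ has a frame measure with bounds $A,B$, then for every $k$ there is a level-$k$ frame with the same bounds that is carried by $\{0\}\cup\cZ_k$.
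\end{proposition}
\begin{proof}
Let $\Gamma$ be the frame measure. By Lemma~\ref{lem:overlap} we may test it on $f(\omega_{n+1},\dots,\omega_{n+k})$. The inner product of this function with $e_\lambda$ is $P_kf(b^{-n-k}\lambda)u_n(\lambda)$, where
\[
u_n(\lambda)=M_n(b^{-n}\lambda)\,\widehat\mu(b^{-n-k}\lambda).
\]
So the image $\sigma_n$ of $|u_n|^2\Gamma$ under $\lambda\mapsto b^{-n-k}\lambda\bmod1$ is a level-$k$ frame with bounds $A,B$. The measure $|M_k|^2\sigma_n$ is the image of the fixed finite measure $|\widehat\mu|^2\Gamma$, so it converges weakly to a multiple of $\delta_0$. Any weak limit point of $(\sigma_n)$ is thus a level-$k$ frame carried by the finite set $\{0\}\cup\{M_k=0\}$.

Take such a frame at level $k+j$ and test it on functions of the last $k$ digits. This shows that its product with $|M_j(b^k\theta)|^2$ is a level-$k$ frame. The product is carried by $\{0\}\cup\{M_k=0\}$ and has mass at most $B|M_j(b^k\theta)|^2$ at $\theta$. Pass to a limit point as $j\to\infty$. If $\theta$ keeps positive mass, then $|M(b^i\theta)|\to1$ as $i\to\infty$. By our normalization, $|M|=1$ only at $0$, so $b^i\theta\to0$ in $\T$. Multiplication by $b$ is expanding near $0$, so $b^i\theta=0$ for large $i$. Hence $\theta\in\{0\}\cup\cZ_k$.
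\end{proof}

\begin{lemma}\label{lem:toP}
If $\{0\}\cup\cZ_k$ carries a level-$k$ frame $\sigma$ with bounds $A,B$, then \eqref{eq:P} holds for this $k$ with $C=B/A$.
\end{lemma}
\begin{proof}
Since $M_k=0$ on $\cZ_k$, we may assume $\E f=0$, that is, $P_kf(0)=0$. Fix $i<k$ and $\zeta\in\cZ$. Let $\Theta=\{\theta:b^i\theta=\zeta\}$ and pick $\theta_0\in\Theta$. For $\theta\in\Theta$, the function $e(\theta x_k)$ lies in the space of functions $e(\theta_0x_k)g(x_k\bmod b^i)$. The upper frame bound, applied to the projection of $f$ on this space, gives
\[
\int_\Theta|P_kf|^2\,d\sigma\le B\sum_r\frac{|c_r|^2}{\PP(x_k\equiv r)},\qquad
c_r=\E\bigl[f\,e(-\theta_0x_k)\one_{\{x_k\equiv r\}}\bigr],
\]
where $r$ runs over the residues modulo $b^i$ that occur. The residue depends only on the last $i$ digits, so $\PP(x_k\equiv r)\ge N^{-i}$. Parseval's identity gives $\sum_r|c_r|^2=b^{-i}\sum_{\theta\in\Theta}|P_kf(\theta)|^2$. Now sum over $i$ and $\zeta$ and use the lower frame bound.
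\end{proof}

\section{Windows and the frame construction}\label{sec:suff}

Assume in this section that there are no exact overlaps. For $\tau\in\T$ and $0\le m\le k$, define
\[
q_m^k(\tau;f)=\Bigl(\frac Nb\Bigr)^{k-m}\sum_{b^{k-m}\theta=\tau}|P_kf(\theta)|^2,\qquad
\bar q_m(\tau;f)=\bigl\|E_m\bigl(f\,e(-\tau x_m)\bigr)\bigr\|^2 .
\]
The first form is defined on $V_k$ and the second on all of $L^2(\mu)$. The right side of \eqref{eq:P} equals $C\sum_{m=1}^k\sum_{\zeta\in\cZ}q_m^k(\zeta;f)$.

\begin{lemma}\label{lem:q}
We have $q_m^k\le\kappa\,\bar q_m$ on $V_k$. If the digits are distinct modulo $b$, then $q_m^k=\bar q_m$ on $V_k$.
\end{lemma}
\begin{proof}
Let $j=k-m$ and write $x_k=b^jx_m+y$ with $y\in D_j$. Then $g=E_m(f\,e(-\tau x_m))$ is a function of $y$, and $P_kf(\theta)=\E[g\,e(-\theta y)]$ when $b^j\theta=\tau$. Fix one such point $\theta_0$. By Parseval's identity,
\[
q_m^k(\tau;f)=N^{-j}\sum_{r\bmod b^j}\Bigl|\sum_{y\in D_j,\ y\equiv r}g(y)e(-\theta_0y)\Bigr|^2 .
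\]
Since $D_j\subset[0,\kappa b^j)$, each inner sum has at most $\kappa$ terms. It has at most one term if the digits are distinct modulo $b$.
\end{proof}

To let $k\to\infty$, we use a fixed point of the transfer operator, as is customary in wavelet theory. Put
\[
h_j(\theta)=\Bigl(\frac Nb\Bigr)^j\sum_{b^j\eta=\theta}|M_j(\eta)|^2
=N^{-j}\sum_{t\in\Z}\#\{(x,y)\in D_j^2:x-y=b^jt\}\,e(-t\theta).
\]
The Fourier coefficients lie in $[0,1]$ and vanish for $|t|\ge\kappa$. They are nondecreasing in $j$, as one sees by appending a common digit to $x$ and $y$. So $h_j$ converges uniformly to a trigonometric polynomial $h\ge0$ with $h(0)\ge1$ and
\begin{equation}\label{eq:h}
h(\theta)=\frac Nb\sum_{b\eta=\theta}|M(\eta)|^2h(\eta).
\end{equation}
If the digits are distinct modulo $b$, then $h=1$. In that case the next lemma says that $\widehat\mu$ has no periodic zero, a condition familiar from \cite{DHL}.

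\begin{lemma}\label{lem:h}
Let $N<b$. There are an integer $R\ge1$ and $c_1>0$ such that, with $J=[-R,R)$,
\[
h(\theta)\le c_1w(\theta)\quad\text{for all }\theta,\qquad\text{where}\quad
w(\theta)=\sum_{t\in J,\ t\equiv\theta\bmod1}|\widehat\mu(t)|^2 .
\]
\end{lemma}
\begin{proof}
Let $u(\theta)=\ord_\theta h$ and $v(\theta)=\min_{t\equiv\theta}\ord_t|\widehat\mu|^2$, where $\ord$ is the order of vanishing. By compactness it suffices to prove $v\le u$. Otherwise $v-u$ has a positive maximum, attained on a set $S$. This set is finite because $\widehat\mu$ is entire. From $\widehat\mu(bt)=M(t)\widehat\mu(t)$ and from \eqref{eq:h}, whose terms are nonnegative,
\[
v(\theta)\le\min_{b\eta=\theta}\bigl(\ord_\eta|M|^2+v(\eta)\bigr),\qquad
u(\theta)=\min_{b\eta=\theta}\bigl(\ord_\eta|M|^2+u(\eta)\bigr).
\]
If $\theta\in S$, every minimizer $\eta$ in the second formula therefore lies in $S$. Since $S$ is finite, multiplication by $b$ permutes $S$, and the minimizer is unique. Summing the second formula over $S$ shows that $M\ne0$ on $S$. The leading Taylor coefficients $c(\cdot)>0$ of $h$ now satisfy
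\[
c(b\eta)=\frac Nb|M(\eta)|^2b^{-u(\eta)}c(\eta)<c(\eta),\qquad\eta\in S.
\]
This is impossible for a permutation of a finite set.
\end{proof}

By \eqref{eq:factor}, for $f\in V_k$ and $k\ge m$,
\begin{equation}\label{eq:qm}
q_m(\tau;f):=\lim_{k'\to\infty}q_m^{k'}(\tau;f)
=\Bigl(\frac Nb\Bigr)^{k-m}\sum_{b^{k-m}\theta=\tau}|P_kf(\theta)|^2h(\theta).
\end{equation}
Since $q_m\le\kappa\bar q_m$, this form extends continuously to $L^2(\mu)$. It satisfies
\begin{gather}
N^m\!\int_\T q_m(\tau;f)\,d\tau=\|f\|^2,\qquad
q_m(\tau;e_{-\xi}f)=q_m(\tau+b^{-m}\xi;f),\label{eq:rules}\\
q_m(\tau;f)=\Bigl(\frac Nb\Bigr)^j\sum_{b^j\eta=\tau}q_{m+j}(\eta;f).\label{eq:consistent}
\end{gather}
The first identity and \eqref{eq:consistent} hold for $q_m^k$ and pass to the limit. For the second identity, let $f\in V_n$. Then $f_k=f\,e(-\xi b^{-k}x_k)$ tends uniformly to $e_{-\xi}f$. By \eqref{eq:qm},
\[
|q_m(\tau;f_k)-q_m(\tau+b^{-m}\xi;f)|\le\kappa\|f\|^2\sup|h(\cdot-b^{-k}\xi)-h|\longrightarrow0.
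\]
Both identities in \eqref{eq:rules} also hold for $\bar q_m$, directly from its definition.

The next lemma realizes these forms by real frequencies.

\begin{lemma}\label{lem:lift}
Let $N<b$. Let $\sigma_m$, $m\ge0$, be finite measures on $\T$ with $\sum_m\int\bar q_m(\tau;f)\,d\sigma_m(\tau)\le r\|f\|^2$ for all $f$. Then the operator with quadratic form $\sum_m\int q_m(\tau;f)\,d\sigma_m(\tau)$ belongs to $\mathcal C(2Rc_1\kappa r)$.
\end{lemma}
\begin{proof}
Define finite measures $\nu_k$ on $\T$ and $\Gamma_k$ on $\R$ by
\[
\nu_k=\sum_{m\le k}\Bigl(\frac Nb\Bigr)^{k-m}\!\int\sum_{b^{k-m}\theta=\tau}\delta_\theta\,d\sigma_m(\tau),\qquad
\Gamma_k=\int\frac{h(\theta)}{w(\theta)}\sum_{t\in J,\ t\equiv\theta}\delta_{b^kt}\,d\nu_k(\theta),
\]
with $0/0=0$. By Lemma~\ref{lem:q}, $\int|P_kf|^2d\nu_k\le\kappa r\|f\|^2$ on $V_k$. For general $f$, write $\omega'$ for the digits after the $k$th. Jensen's inequality gives $|\langle f,e_{b^kt}\rangle|^2\le\E_{\omega'}|P_k(f(\cdot,\omega'))(t)|^2$. Hence $\|S_{\Gamma_k}\|\le2Rc_1\kappa r$. For $f\in V_k$, \eqref{eq:factor} and \eqref{eq:qm} give
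\[
\langle S_{\Gamma_k}f,f\rangle=\int|P_kf|^2h\,d\nu_k=\sum_{m\le k}\int q_m(\tau;f)\,d\sigma_m(\tau).
\]
Let $k\to\infty$, and use the density of $\bigcup_kV_k$.
\end{proof}

Put $H_j(g)=\sum_{m>j}\sum_{\zeta\in\cZ}q_m(\zeta;g)$, and define $\bar H_j$ in the same way from $\bar q_m$. In the rest of this section, $X\lesssim Y$ means $X\le cY$ with $c$ depending only on $b$, $D$ and the constant in \eqref{eq:P}.

\begin{lemma}\label{lem:H}
Assume condition \textup{(iii)}. For $j\ge0$ and $g\in L^2(\mu)$,
\begin{gather}
\bar H_j(g)\lesssim\|(E_{j-\ell}-E_\infty)g\|^2,\label{eq:Hup}\\
\|E_jg\|^2\lesssim H_j(g)+\|(E_{j-\ell}-E_j)g\|^2+|\E g|^2 .\label{eq:Hlow}
\end{gather}
\end{lemma}
\begin{proof}
For $\zeta\in\cZ$ and $m\ge1$, the function $e(-\zeta x_m)$ has mean zero and depends only on the digits with indices in $(m-\ell,m]$. Hence
\begin{equation}\label{eq:local}
\bar q_m(\zeta;g)=\bar q_m\bigl(\zeta;(E_{m-\ell}-E_m)g\bigr)\le\|(E_{m-\ell}-E_m)g\|^2 .
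\end{equation}
Summation gives \eqref{eq:Hup}. If $g\in V_n$, the terms with $m\ge n+\ell$ vanish, so we may let $k\to\infty$ in \eqref{eq:P}. This gives $\Var g\le CH_0(g)$, which extends to all $g$ by continuity. By \eqref{eq:local}, $H_0(E_jg)=H_j(E_jg)$. Therefore
\[
\Var(E_jg)\le2CH_j(g)+2CH_j(g-E_jg),
\]
and \eqref{eq:Hup} applied to $g-E_jg$ yields \eqref{eq:Hlow}.
\end{proof}

\begin{proposition}\label{prop:T}
If $N<b$ and condition \textup{(iii)} holds, then there are operators $T_n$ satisfying \textup{(A1)--(A3)}.
\end{proposition}
\begin{proof}
Fix $n\ge1$. We shall choose a large integer $L\ge\ell$, and then a large integer $W$. We require from the start that $b^{2L}>2R$ and that $h\ge1/2$ on $b^{-2L}J$. The windows are the intervals $(a,a+2L]$ with
\[
a\in\mathcal A=\{n+2Li:0\le i<W\}.
\]
They fill $(n,n']$, where $n'=n+2LW$. Put $f_{a,t}=e_{-b^at}f$. By \eqref{eq:rules} for $\bar q_a$,
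\begin{equation}\label{eq:parseval}
N^a\int_J\|E_af_{a,t}\|^2\,dt=2R\|f\|^2 .
\end{equation}

Let $\PP_f$ be the measure $N^{n'}q_{n'}(\tau;f)\,d\tau$ on $\T$. It has mass $\|f\|^2$. By \eqref{eq:consistent}, the variable $\tau_m=b^{n'-m}\tau$ has density $N^mq_m(\cdot\,;f)$ under $\PP_f$. Define
\[
\phi_a=(b/N)^{2L}\,\one\{\tau_{a+2L}\in b^{-2L}J\},\qquad
\phi=\frac1W\sum_{a\in\mathcal A}\phi_a,\qquad c_0=\frac1{4c_1}.
\]
We use two quadratic forms:
\[
T'(f)=\frac1{WL}\sum_{a\in\mathcal A}\ \sum_{j=a+L+1}^{a+2L}N^a\int_JH_j(f_{a,t})\,dt,
\qquad T''(f)=\PP_f(\phi<c_0).
\]

\emph{Step 1: uniform bounds.} By \eqref{eq:rules}, both forms are of the kind in Lemma~\ref{lem:lift}. Replace each $q_m$ by $\bar q_m$. The second form is then at most $\|f\|^2$. The first is $\lesssim\|f\|^2$, by \eqref{eq:Hup} and \eqref{eq:parseval}, because $j-\ell\ge a$. So $T',T''\in\mathcal C(r)$ with $r$ independent of $n$, $L$ and $W$.

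\emph{Step 2: the lower bound.} A change of variables and \eqref{eq:rules} give
\[
\int\phi_a\,d\PP_f=N^a\int_Jq_{a+2L}(0;f_{a,t})\,dt
\le\kappa N^a\int_J\|E_jf_{a,t}\|^2\,dt\qquad(j\le a+2L).
\]
Apply \eqref{eq:Hlow}, and average over $a+L<j\le a+2L$ and over $a$. The sum of $\|(E_{j-\ell}-E_j)g\|^2$ over these $j$ is at most $\ell\|E_ag\|^2$. By \eqref{eq:parseval},
\[
\|f\|^2-T''(f)\le\frac1{c_0}\int\phi\,d\PP_f
\le c_2\Bigl(T'(f)+\frac{\|f\|^2}L+\langle Qf,f\rangle\Bigr),
\]
where $c_2$ is independent of $n,L,W$, and
\[
\langle Qf,f\rangle=\frac1W\sum_{a\in\mathcal A}N^a\int_J|\langle f,e_{b^at}\rangle|^2\,dt.
\]
The operator $Q$ is compact. So for $L\ge2c_2$, the operator $T_n=2T''+2c_2T'$ satisfies (A1) and (A3).

\emph{Step 3: $T'$ is small on $V_n$.} Let $f\in V_n$ with $\|f\|=1$, and let $j>a+L$ and $t\in J$. Write $f_{a,t}=g'g''$, where $g''=e(-b^at\sum_{i>j-\ell}\omega_ib^{-i})$ and $g'\in V_{j-\ell}$. Then $E_{j-\ell}f_{a,t}=(\E g')g''$, and $|g''-1|\lesssim b^{-L}$. Consequently
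\[
\|(E_{j-\ell}-E_\infty)f_{a,t}\|\lesssim b^{-L}|\E g'|\le b^{-L}\|E_af_{a,t}\|.
\]
By \eqref{eq:Hup} and \eqref{eq:parseval}, $T'(f)\lesssim b^{-2L}$.

\emph{Step 4: $T''$ is small on $V_n$.} For the same $f$ and $n\le m\le n'$, the density of $\tau_m$ is $N^m|P_mf|^2h$. By \eqref{eq:factor}, given $\tau_a=\theta$, the variable $\tau_{a+2L}$ takes each value $\eta$ with $b^{2L}\eta=\theta$ with probability
\[
(N/b)^{2L}|M_{2L}(\eta)|^2h(\eta)/h(\theta).
\]
Since $|M_{2L}(b^{-2L}t)|\ge|\widehat\mu(t)|$, Lemma~\ref{lem:h} gives, almost surely,
\[
\E_{\PP_f}[\phi_a\mid\tau_a=\theta]
=\sum_{t\in J,\ t\equiv\theta}|M_{2L}(b^{-2L}t)|^2\,\frac{h(b^{-2L}t)}{h(\theta)}
\ge\frac{w(\theta)}{2h(\theta)}\ge2c_0 .
\]
Each $\tau_m$ with $m\le a$ is a function of $\tau_a$. So the variables $\phi_a-\E_{\PP_f}[\phi_a\mid\tau_a]$ are martingale differences, bounded by $(b/N)^{2L}$. Chebyshev's inequality gives
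\[
T''(f)\le\frac{(b/N)^{4L}}{c_0^2W}.
\]

Choose $L$ and then $W$ so that $\langle T_nf,f\rangle\le\|f\|^2/n$ on $V_n$. The operators $T_n$ are uniformly bounded, so (A2) follows.
\end{proof}

\begin{proof}[\bf Proof of the equivalences in Theorem~\ref{thm:main}]
Lemma~\ref{lem:disc} shows that (i) and (ii) are equivalent. Proposition~\ref{prop:conc} and Lemma~\ref{lem:toP} show that (ii) implies (iii). Assume (iii). By Lemma~\ref{lem:overlap} there are no exact overlaps, so $N\le b$. If $N=b$, then $\mu$ is normalized Lebesgue measure on its support, and Lebesgue measure is a frame measure by Plancherel's theorem. If $N<b$, then Proposition~\ref{prop:T} and Theorem~\ref{thm:glue} give (ii).
\end{proof}

\section{A finite test and arithmetic consequences}\label{sec:test}

We reduce (iii) to a finite problem by the Bellman-function method, reading digits from the least significant end. For $S\subset\{0,\dots,\kappa\}$ and $0\le r<b$, let
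\[
S_r=\{s'\in\Z:r+bs'\in S+D\}\subset\{0,\dots,\kappa\}.
\]
Let $\mathcal S$ be the finite family of nonempty sets obtained from $\{0\}$ by iterating these operations, including $\{0\}$ itself. Its members are the sets of quotients $\lfloor x/b^i\rfloor$, where $x$ runs over one residue class of $D_i$ modulo $b^i$. By induction on $i$, there are no exact overlaps if and only if
\begin{equation}\label{eq:direct}
|S+D|=N|S|\qquad\text{for all }S\in\mathcal S.
\end{equation}

Let $G=\{\theta\in\T:b^\ell\theta=0\}$. Let $\mathcal V\subset\mathbb C^G$ be spanned by the functions $\theta\mapsto e(-\theta x)$, $x\in D_\ell$. Given $\mathbf w=(w_y)\in\mathcal V^{S+D}$, define $\mathbf w^r=(w_{r+bs'})_{s'\in S_r}$. Define $\mathbf v\in\mathcal V^S$ and a Hermitian form $L_S$, depending on $C$, by
\begin{gather*}
v_s(\theta)=\frac1N\sum_{d\in D}e(-\theta d)\,w_{s+d}(b\theta),\\
L_S(\mathbf w)=C\sum_{\zeta\in\cZ}\Bigl|\sum_{s\in S}e(-\zeta s)v_s(\zeta)\Bigr|^2
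-\frac1N\sum_{s\in S}\sum_{d\in D}|w_{s+d}(0)-v_s(0)|^2 .
\end{gather*}
Sums over $r$ below omit the empty sets $S_r$.

\begin{proposition}\label{prop:test}
Condition \textup{(iii)} holds if and only if \eqref{eq:direct} holds and there are $C>0$ and Hermitian forms $F_S$ on $\mathcal V^S$, $S\in\mathcal S$, such that:
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item $F_{\{0\}}\ge0$;
\item $F_S(\mathbf v)\le0$ whenever every $v_s$ is a scalar multiple of $M_\ell|_G$;
\item $F_S(\mathbf v)\le L_S(\mathbf w)+\frac1N\sum_rF_{S_r}(\mathbf w^r)$ for all $\mathbf w\in\mathcal V^{S+D}$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:overlap} we may assume \eqref{eq:direct}. Let $d_0,d_1,\dots$ be independent uniform digits, and consider functions $g$ of finitely many of them. If a power of $b$ annihilates $\theta$, then $\hat g(\theta)=\E[g\,e(-\theta\sum_jd_jb^j)]$ is well defined. The restrictions $\hat g|_G$ fill $\mathcal V$. For $\mathbf g=(g_s)_{s\in S}$, put
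\[
\mathcal D_S(\mathbf g)=C\sum_{i\ge0}\Bigl(\frac Nb\Bigr)^i\sum_{b^i\theta\in\cZ}
\Bigl|\sum_{s\in S}e(-\theta s)\hat g_s(\theta)\Bigr|^2-\sum_{s\in S}\Var g_s .
\]
If $g$ depends on $d_0,\dots,d_{k-1}$, then $\hat g(\theta)=P_kg(\theta)\prod_{j\ge k}M(b^j\theta)$, where $d_j$ is identified with $\omega_{k-j}$. Hence the terms with $i\ge k$ vanish. It also follows that the first sum in $\mathcal D_{\{0\}}(g)$ is at most the right side of \eqref{eq:P} at level $k$, and equals it at level $k+\ell$. So (iii) is equivalent to $\mathcal D_{\{0\}}\ge0$ for some $C$.

Put $g'_{s+d}=g_s(d,\cdot)$, $w_y=\widehat{g'_y}|_G$ and $\mathbf g^r=(g'_{r+bs'})_{s'\in S_r}$. Then $\hat g_s|_G=v_s$, and
\[
\sum_{s\in S}e(-\theta s)\hat g_s(\theta)
=\frac1N\sum_re(-\theta r)\sum_{s'\in S_r}e(-b\theta s')\,\widehat{g'_{r+bs'}}(b\theta).
\]
Apply Parseval's identity in $r$ to the terms with $i\ge1$, and split each variance according to $d_0$. This gives
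\begin{equation}\label{eq:bellman}
\mathcal D_S(\mathbf g)=L_S(\mathbf w)+\frac1N\sum_r\mathcal D_{S_r}(\mathbf g^r).
\end{equation}

Assume (F1)--(F3). We claim that $\mathcal D_S(\mathbf g)\ge F_S((\hat g_s|_G)_s)$. For constant $g_s$ the left side is zero, and this is (F2). The general case follows from \eqref{eq:bellman} and (F3), by induction on the number of digits. Now (F1) gives (iii).

Conversely, assume (iii), and define
\[
F_S(\mathbf v)=\inf\{\mathcal D_S(\mathbf g):\hat g_s|_G=v_s\text{ for all }s\in S\}.
\]
Then (F1) and (F2) hold. If $F_S$ is finite everywhere, then \eqref{eq:bellman}, with all but one $\mathbf g^r$ equal to zero, shows that each $F_{S_r}$ is too. So all $F_S$ are finite, and \eqref{eq:bellman} gives (F3).

It remains to see that $F_S$ is a Hermitian form. Finiteness forces $\mathcal D_S\ge0$ on the kernel of $\mathbf g\mapsto(\hat g_s|_G)_s$. Let $\iota$ be a linear right inverse of this map. Completing the square gives $F_S(\mathbf v)=\mathcal D_S(\iota\mathbf v)-\|\mathcal D_S(\cdot,\iota\mathbf v)\|_*^2$, where $\|\cdot\|_*$ is the Hilbert norm dual to the seminorm $\mathcal D_S^{1/2}$ on that kernel. This is Hermitian in $\mathbf v$.
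\end{proof}

Conditions (F1)--(F3) are finitely many linear matrix inequalities, with algebraic coefficients, in $C$ and the entries of the forms $F_S$. The first-order theory of the real field is decidable \cite{Tarski}. This proves the last assertion of Theorem~\ref{thm:main}.

\begin{proof}[\bf Proof of Corollary~\ref{cor:rigid}]
The first statement is \eqref{eq:P} with $k=1$. Now let $D$ be rigid on $Z=\{\zeta\in\cZ:b\zeta=0\}$. The digits are distinct modulo $b$, since otherwise some $\one_d-\one_{d'}$ would contradict rigidity. For $\zeta\in Z$ we have $e(-\zeta x_m)=e(-\zeta\omega_m)$. Rigidity gives $c>0$ with $\sum_{\zeta\in Z}|P_1g(\zeta)|^2\ge c\Var g$ for all $g:D\to\mathbb C$. Apply this to $E_{m-1}f$ as a function of $\omega_m$. By Lemma~\ref{lem:q},
\[
\sum_{\zeta\in Z}q_m^k(\zeta;f)=\sum_{\zeta\in Z}\bar q_m(\zeta;f)\ge c\,\|(E_{m-1}-E_m)f\|^2 .
\]
Summing over $1\le m\le k$ gives \eqref{eq:P}.
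\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:prime}]
The trees below are the $p$-homogeneous trees of \cite{FFS}. The set $\cZ_k$ consists of the points of order $p^j$ with $j\in\cI_k:=\cI+\{0,a,\dots,(k-1)a\}$. The arithmetic condition in the corollary is equivalent to
\begin{equation}\label{eq:count}
N^k=p^{|\cI_k|}\qquad\text{for all }k.
\end{equation}

Suppose that \eqref{eq:count} holds. Let $\Theta=\{\sum_{j\in\cI_k}c_jp^{-j}:0\le c_j<p\}$. Nonzero differences of points of $\Theta$ lie in $\cZ_k$, so the $N^k$ functions $e(\theta x_k)$, $\theta\in\Theta$, form an orthonormal basis of $L^2(D^k)$. Lemma~\ref{lem:toP} gives (iii), and hence a Fourier frame.

Suppose next that a frame exists, and identify $D^k$ with $D_k$. The polynomial $P_kf$ vanishes at all points of order $p^j$ exactly when, within each class modulo $p^{j-1}$, the sums of $f$ over the $p$ subclasses modulo $p^j$ are equal. For $j\in\cI_k$ this holds for $f=1$. So in the tree of residue classes that meet $D_k$, every vertex of level $j-1$ has $p$ children. Starting at the root, keep all children at these levels and one child at each other level. The result is a set $Y\subset D_k$ with $|Y|=p^{|\cI_k|}$ and $P_k\one_Y=0$ on $\cZ_k$. By \eqref{eq:P}, $Y=D_k$. This proves \eqref{eq:count}.

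To deduce spectrality, recall that $(b,\mathcal E,\mathcal L)$ is a Hadamard triple if the matrix $(e(dl/b))_{d\in\mathcal E,\,l\in\mathcal L}$ is square with orthogonal columns. We use the following case of a theorem of An and Lai \cite[Theorem~2.4]{AL}. Let $D^{(-1)}=\{0\}$ and $D^{(j)}=\bigcup_{d\in D^{(j-1)}}(d+b^j\mathcal E_j(d))$, and let $D=D^{(n)}$. Suppose there are sets $\mathcal L_j\subset\Z$ such that $(b,\bigoplus_j\mathcal E_j(d_j),\bigoplus_j\mathcal L_j)$ is a Hadamard triple for every nonempty set of indices $j\le n$ and all $d_j\in D^{(j-1)}$. Then $\mu_{b,D}$ is spectral.

Take $D^{(j)}$ to be the set of least residues of $D$ modulo $b^{j+1}$. Let $\cI^{(j)}=(\cI-aj)\cap[1,a]$ and $\mathcal L_j=\{\sum_{i\in\cI^{(j)}}c_ip^{a-i}:0\le c_i<p\}$. By the tree structure just found, $\mathcal E_j(d)$ has $|\mathcal L_j|$ elements, and its mask vanishes at all points of order $p^i$ with $i\in\cI^{(j)}$. The sets $\cI^{(j)}$ are disjoint, and masks multiply under sums. So all the required matrices are square with orthogonal columns, and $\mu_{b,D}$ is spectral.

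Finally, an orthonormal basis is a frame. If $a=1$, the arithmetic condition forces $N=b$, so $\mu$ is absolutely continuous.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:example}]
The digits come from a classical minimal vanishing sum of roots of unity \cite{CJ}. Let $z=e(1/30)$. Then
\[
z^5\sum_{d\in D}f(d)z^d=\bigl(f(0)z^5+f(20)z^{25}\bigr)+\bigl(f(1)z^6+f(7)z^{12}+f(13)z^{18}+f(19)z^{24}\bigr).
\]
The roots in the first bracket form a basis of $\Q(e(1/3))$ and have sum $1$. Those in the second form a basis of $\Q(e(1/5))$ and have sum $-1$. The two fields meet in $\Q$. So for rational $f$, the sum vanishes exactly when $f$ is constant. Vanishing at all primitive $30$th roots means divisibility by $\Phi_{30}$, which is a rational linear condition. Hence the points of order $30$ lie in $\cZ$, and $D$ is rigid on them. Corollary~\ref{cor:rigid} gives a Fourier frame.

We next show that $\cos(40\pi\zeta)\le-1/2$ for all $\zeta\in\cZ$. Let $z=e(\zeta)$ have order $s$. If $p^2\mid s$, then $1,z,\dots,z^{p-1}$ are independent over $\Q(z^p)$, so $\sum z^d$ vanishes separately on each class of $D$ modulo $p$. For $p=3$ and $p=5$ some class is a singleton, so this cannot happen. For $p=2$ it gives $z^{20}=-1$. Otherwise $s\mid30$. If $s\mid10$, the sum is $2+z+z^3+z^7+z^9$, which equals $6$, $-2$ or $2-z^5$ and is never zero. So $3\mid s$, and $z^{20}$ is a primitive cube root of unity.

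Suppose that a tight frame measure exists, normalized so that $A=B=1$. Proposition~\ref{prop:conc} gives a level-one frame $\sigma$ on $\{0\}\cup\cZ$ with these bounds. Testing on $1$ and on $\one_0$ gives $\sigma(\{0\})=1$ and $\sigma(\T)=6$. Since $\one_0\perp\one_{20}$, polarization gives
\[
0=\int\cos(40\pi\theta)\,d\sigma(\theta)\le1-\frac52,
\]
a contradiction.
\end{proof}

\section{Reciprocal-power ratios}\label{sec:roots}

Let $\mu=\mu_{\beta,D}$ be as in Theorem~\ref{thm:roots}. Its coding map is injective, and $\mu$ is the normalized restriction of $\mathcal H^\alpha$ to $K$, where $\alpha=\log N/\log\beta$. Let $\delta>0$ be the least distance between two first-level cylinders. Distinct cylinders of level $n$ are then more than $\delta\beta^{-n}$ apart.

Fix $t\in\R$. Let $G_n$ be the union of the level-$n$ cylinders whose translate by $t$ is again a level-$n$ cylinder. These sets increase to a set $G_\infty$. The following lemma is close to results of Elekes, Keleti and M\'ath\'e~\cite{EKM}.

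\begin{lemma}\label{lem:exact}
Almost every point of $K\cap(K-t)$ lies in $G_\infty$.
\end{lemma}
\begin{proof}
There is $\gamma>0$ with $\mu(K\setminus(K+s))\ge\gamma$ for all $s\ne0$. Indeed, for $|s|<\delta$ this measure is unchanged when $s$ is replaced by $\beta s$. For $|s|\ge\delta$, the set $K+s$ misses a fixed neighbourhood of one endpoint of $K$.

Let $K'=K-t$. By the density theorem, almost every $x\in K\cap K'$ satisfies
\begin{equation}\label{eq:density}
\mathcal H^\alpha\bigl((K\triangle K')\cap[x-r,x+r]\bigr)=o(r^\alpha)\qquad(r\to0).
\end{equation}
Fix such an $x$. By Ahlfors regularity, every point of either set within $O(\beta^{-n})$ of $x$ is within $o(\beta^{-n})$ of the other set.

Fix $n_0$ with $\beta^{-n_0}\operatorname{diam}K<\delta/2$. Let $y$ be the minimum of the level-$n$ cylinder containing $x$, and let $U$ be the level-$(n+n_0)$ cylinder containing $y$. Some level-$(n+n_0)$ cylinder $U'$ of $K'$ comes within $o(\beta^{-n})$ of $y$. Since $K$ misses $(y-\delta\beta^{-n},y)$, we must have $\min U'=y+o(\beta^{-n})$. Thus, for large $n$, $U'$ is a translate of $U$ that meets $K$ only inside $U$. If $U'\ne U$, a proportion at least $\gamma$ of $U'$ lies outside $K$, which contradicts \eqref{eq:density} for large $n$. So $U\subset G_\infty$.

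Hence $G_\infty$ fills a proportion at least $N^{-n_0}$ of every small cylinder containing $x$. By martingale convergence, almost every such $x$ lies in $G_\infty$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:roots}]
Write $x=\sum_{r=0}^{m-1}\beta^rY_r$, where $Y_r=\sum_{i\ge1}\omega_{mi-r}b^{-i}$. The $Y_r$ are independent with law $\mu_{b,D}$. If $\Gamma$ is a frame measure for $\mu$, then testing on functions of $Y_0$ shows that $\prod_{r=1}^{m-1}|\widehat{\mu_{b,D}}(\beta^r\lambda)|^2\,d\Gamma(\lambda)$ is one for $\mu_{b,D}$. Lemma~\ref{lem:disc} gives one implication.

Conversely, let $\Lambda$ give a Fourier frame for $\mu_{b,D}$. The vector $Y=(Y_r)$ determines $x$, so the functions $\chi_\xi=e(\xi\cdot Y)$, $\xi\in\Lambda^m$, form a frame for $L^2(\mu)$. It suffices to show that the rank-one projection onto each $\chi_\xi$ is a norm limit of operators $S_\Gamma$ with $\Gamma$ finite. Adding approximations whose total error is below the lower frame bound then gives a frame measure.

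The dual of the compact operators is the trace class. By the Hahn--Banach theorem, it is therefore enough to prove the following: if $X$ is self-adjoint and of trace class, and $\langle Xe_\lambda,e_\lambda\rangle\ge0$ for all $\lambda\in\R$, then $\langle X\chi_\xi,\chi_\xi\rangle\ge0$.

Let $U_tf(x)=f(x+t)\one_K(x+t)$, a contraction on $L^2(\mu)$. Choose an even Schwartz function $\psi\ge0$ with $\int\psi=1$, such that $\widehat\psi\ge0$ is supported in $[-\delta,\delta]$. Put
\[
S_{n,t}f(x)=N^n\int\widehat\psi\bigl(\beta^n(x+t-y)\bigr)f(y)\,d\mu(y).
\]
An interval of length $2\delta\beta^{-n}$ meets at most two level-$n$ cylinders, so $\|S_{n,t}\|\le2$ by Schur's test.

Let $f$ depend on finitely many digits, and let $\vartheta$ be the shift. For large $n$ and $x\in G_n$, we have $S_{n,t}f(x)=f(x+t)\,(\widehat\psi*\mu)(\vartheta^nx)$. Outside $G_n$, the function $S_{n,t}f$ is uniformly bounded, and by Lemma~\ref{lem:exact} the measure of its support there tends to zero. Hence $S_{n,t}\to cU_t$ weakly, where $c=\int\widehat\psi*\mu\,d\mu>0$. Moreover,
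\[
\Tr(XS_{n,t})=N^n\int\psi(\lambda)\,\langle Xe_{\beta^n\lambda},e_{\beta^n\lambda}\rangle\,e(\beta^n\lambda t)\,d\lambda
\]
is a positive definite function of $t$. So $t\mapsto\Tr(XU_t)$ is positive definite as well.

The numbers $1,\beta,\dots,\beta^{m-1}$ are independent over $\Q$. Indeed, if $\beta$ has degree $j$, its norm has modulus $\beta^j$ and is an integer, so $j=m$. For $\mathbf t\in b^{-k}\Z^m$, write $t=\sum_r\beta^rt_r$. By Lemma~\ref{lem:exact}, $Y(x+t)-Y(x)$ is rational for almost every $x\in K\cap(K-t)$, so it equals $\mathbf t$. Consequently $U_t=0$ for all but finitely many $\mathbf t$, and $\chi_\xi U_t\overline{\chi_\xi}=e(-\xi\cdot\mathbf t)U_t$. A finitely supported positive definite function on a lattice has a nonnegative Fourier series. Therefore
\[
\Tr\bigl(X\chi_\xi B_k\overline{\chi_\xi}\bigr)\ge0,\qquad\text{where}\quad
B_k=N^{-mk}\sum_{\mathbf t\in b^{-k}\Z^m}U_t .
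\]
The first $mk$ digits contribute an element of $b^{-k}\Z^m$ to $Y$. So $B_k$ is the tensor product of averaging over these digits with a copy of $B_0$ acting on the later ones. Thus $\|B_k\|=\|B_0\|$, and $B_k$ converges weakly to $\langle B_01,1\rangle$ times the projection onto the constants. Since $\langle B_01,1\rangle\ge1$, we obtain $\langle X\chi_\xi,\chi_\xi\rangle\ge0$.
\end{proof}

\section{Scope and the remaining problem}\label{sec:scope}

After an affine change of variables, Theorem~\ref{thm:main} covers all rational digit sets. Together with the equal-weight theorem of \cite{DL}, it also covers arbitrary weights when the pieces do not overlap.

The proof uses the fact that the mask has finitely many zeros on $\T$. For incommensurable digits, or for self-affine measures in higher dimensions, the zeros on the relevant torus may form curves or larger varieties. Theorem~\ref{thm:glue} does not depend on this, but we do not have a criterion in that generality. Our frames are also not explicit, since the proof passes through weak limits and the discretization theorem.

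Finally, the construction gives no control of redundancy. By Corollary~\ref{cor:prime}, in a prime-power base an exponential Riesz basis exists only for spectral measures. We do not know whether this holds in other bases.

\begin{problem}
Does the measure in Corollary~\ref{cor:example} admit a Riesz basis of exponentials? More generally, which of the measures satisfying \eqref{eq:P} do?
\end{problem}

\begin{thebibliography}{99}
\bibitem{AL} L. An and C.-K. Lai, Product-form Hadamard triples and its spectral self-similar measures, arXiv:2209.05616.
\bibitem{BG} C. Bandt and S. Graf, Self-similar sets 7. A characterization of self-similar fractals with positive Hausdorff measure, \emph{Proc. Amer. Math. Soc.} 114 (1992).
\bibitem{CJ} J. H. Conway and A. J. Jones, Trigonometric Diophantine equations (On vanishing sums of roots of unity), \emph{Acta Arith.} 30 (1976).
\bibitem{PLT} J. de Dios Pont, L. Liehr and M. A. Taylor, Cantor measures with odd base do not admit Fourier frames, arXiv:2607.08656.
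\bibitem{DHW} D. E. Dutkay, D. Han and E. Weber, Continuous and discrete Fourier frames for fractal measures, \emph{Trans. Amer. Math. Soc.} 366 (2014).
\bibitem{DHL} D. E. Dutkay, J. Haussermann and C.-K. Lai, Hadamard triples generate self-affine spectral measures, \emph{Trans. Amer. Math. Soc.} 371 (2019); arXiv:1607.08024.
\bibitem{DL} D. E. Dutkay and C.-K. Lai, Uniformity of measures with Fourier frames, \emph{Adv. Math.} 252 (2014).
\bibitem{EKM} M. Elekes, T. Keleti and A. M\'ath\'e, Self-similar and self-affine sets: measure of the intersection of two copies, \emph{Ergodic Theory Dynam. Systems} 30 (2010).
\bibitem{FFS} A. Fan, S. Fan and R. Shi, Compact open spectral sets in $\Q_p$, \emph{J. Funct. Anal.} 271 (2016).
\bibitem{FS} D. Freeman and D. Speegle, The discretization problem for continuous frames, \emph{Adv. Math.} 345 (2019).
\bibitem{FSW} X.-Y. Fu, Z.-J. Song and W.-J. Wang, A Walsh--quotient obstruction for Fourier frames on odd reciprocal-power Bernoulli convolutions, arXiv:2607.10547.
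\bibitem{FW} X.-Y. Fu and W.-J. Wang, Nonexistence of frame measures for separated uniform consecutive-digit Bernoulli convolutions, arXiv:2608.19676.
\bibitem{HLL} X.-G. He, C.-K. Lai and K.-S. Lau, Exponential spectra in $L^2(\mu)$, \emph{Appl. Comput. Harmon. Anal.} 34 (2013).
\bibitem{Hut} J. E. Hutchinson, Fractals and self-similarity, \emph{Indiana Univ. Math. J.} 30 (1981).
\bibitem{JP} P. E. T. Jorgensen and S. Pedersen, Dense analytic subspaces in fractal $L^2$-spaces, \emph{J. Anal. Math.} 75 (1998).
\bibitem{LW} I. {\L}aba and Y. Wang, On spectral Cantor measures, \emph{J. Funct. Anal.} 193 (2002).
\bibitem{LaiWang} C.-K. Lai and Y. Wang, Non-spectral fractal measures with Fourier frames, \emph{J. Fractal Geom.} 4 (2017).
\bibitem{Schief} A. Schief, Separation properties for self-similar sets, \emph{Proc. Amer. Math. Soc.} 122 (1994).
\bibitem{Str} R. S. Strichartz, Mock Fourier series and transforms associated with certain Cantor measures, \emph{J. Anal. Math.} 81 (2000).
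\bibitem{Tarski} A. Tarski, \emph{A Decision Method for Elementary Algebra and Geometry}, University of California Press, 1951.
\bibitem{Wang} W.-J. Wang, Frame measure rigidity and fiber entropy for homogeneous self-similar measures, arXiv:2611.14002.
\bibitem{WT} Z. Wang and W. Tang, Entropy and frame measures for self-similar measures, arXiv:2611.09190.
\end{thebibliography}

\end{document}
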